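# Finite-time blow-up for the primitive equations with vertical viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the primitive equations with only vertical viscosity, also called the hydrostatic Navier–Stokes equations, develop singularities in finite time from real-analytic data, without forcing. The result holds for every viscosity and rotation rate, with stress-free or no-slip walls, and for data arbitrarily small in any $C^r$ norm. The vertical velocity blows up at a power rate. Blow-up persists when a horizontal dissipation $(-\Delta_h)^{\alpha/2}$ with $\alpha\le1$ is added, and this range is sharp in two dimensions. In the stress-free case, blow-up data are dense near unstable shear flows among data depending on one horizontal variable.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. On $\mathbb T^2\times(0,\pi)$ consider
$$
\begin{gathered}
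\partial_tV+V\cdot\nabla_hV+w\partial_zV+f_0V^\perp+\nabla_hp=\nu\partial_z^2V-\mu(-\Delta_h)^{\alpha/2}V,\\
\partial_zp=0,\qquad \nabla_h\cdot V+\partial_zw=0,\qquad w|_{z=0,\pi}=0.
\end{gathered}\tag{1.1}
$$
Here $V=(u,v)$ and $V^\perp=JV=(-v,u)$. We treat two boundary conditions.

* **(SF)** $\nu\ge0$, and $V$ extends smoothly to an even $2\pi$-periodic function of $z$. In particular, $\partial_zV=0$ at the walls.
* **(NS)** $\nu>0$, and $V=0$ at the walls.

The main case is $\nu>0$, $\mu=0$. For $\mu=0$, solutions of (1.1) also solve the primitive equations with temperature, for any diffusivities, with zero temperature and zero heat source. Up to rescaling, (SF) is the setting of Hu, Lin, Raydan and Tang [1].

### 1.1 Previous results

With full viscosity the equations are globally regular (Cao–Titi [2]), and horizontal viscosity alone suffices (Cao–Li–Titi [3]). The error analysis of physics-informed neural networks in [1] rests on these theorems.

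With only vertical viscosity, the equations are linearly ill-posed in Sobolev spaces (Renardy [4]). They are locally well-posed for analytic data (Lin–Liu–Titi [5]) and, in two dimensions, for convex Gevrey data (Gérard-Varet–Masmoudi–Vicol [6]). Two-dimensional solutions are global if the data are small relative to their radius of analyticity (Paicu–Zhang–Zhang [7]; also [5]). For general data, [1, §1.1] records that "whether smooth solutions exist globally or form singularity in finite time is still open."

In two dimensions with $\nu=0<\mu$, Lin and Tan [8] proved global regularity for $1<\alpha\le2$, improving on [9, 10]. For $\alpha<1$, and for large data at $\alpha=1$, the known negative result is Sobolev ill-posedness (Abdo–Lin–Tan [9]). This does not decide whether analytic solutions are global.

To my knowledge, blow-up was previously known only for $\nu=\mu=0$ [11–15]. Those results study the solution along a single vertical line, and the full solution may break down earlier elsewhere (see [15]). The symmetric reduction to a line gives no blow-up for $\nu>0$, because the viscous Proudman–Johnson equation is globally regular [16].

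### 1.2 New results

Throughout, fix $f_0\in\mathbb R$, $\mu\ge0$, $0<\alpha\le1$, the viscosity $\nu$, and an exponent
$$s\in(0,1)\ \text{ in case (SF)},\qquad s=\tfrac12\ \text{ in case (NS)}.$$
Our solutions depend only on $(t,x,z)$, where $x$ is the first horizontal variable. A solution is called *regular on $[0,T)$* if the following holds.

* In case (SF), it is smooth for $0\le t<T$ and real analytic in $(x,z)$.
* In case (NS), it is real analytic in $x$, smooth up to the walls for $0<t<T$, and $V\in C([0,T);H^1)$. Restarting at a positive time gives a solution that is also smooth up to its initial time.

**Theorem 1 (blow-up).** *For every sufficiently small $T>0$, (1.1) has a regular solution on $[0,T)$ with real-analytic initial datum and the following properties.*

*(a) For every nonempty open interval $I\subset\mathbb T$ there is $c_I>0$ such that, for all $t$ close to $T$,*
$$
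\pi\|\partial_xu(t)\|_{L^1(I\times(0,\pi))}\ge\|w(t)\|_{L^1(I\times(0,\pi))}\ge \frac{c_I}{(T-t)^{1-s}\,|\log(T-t)|^{5}} .\tag{1.2}
$$

*(b) $V$ extends continuously to $t=T$. In case (SF), every $\partial_z^jV$ is bounded and*
$$\|\partial_xV(t)\|_{L^\infty}+\|w(t)\|_{L^\infty}\le C(T-t)^{s-1}.$$

*(c) If $f_0=0$, then $v\equiv0$, so the solution solves the two-dimensional equations.*

*(d) Suppose $\mu=0$ or $\alpha<1$. Given $r\in\mathbb N$ and $\varepsilon>0$, one can also require $\|V(0)\|_{C^r}<\varepsilon$. The threshold for $T$ then depends on $r$ and $\varepsilon$.*

This answers the question quoted above. Together with [8], it shows that for $\nu=0<\mu$ and $0<\alpha\le2$, all smooth two-dimensional solutions are global **if and only if $\alpha>1$**. In particular, critical dissipation does not prevent blow-up.

Theorem 1 follows from a result that prescribes the singularity. Let $\mathcal P$ be the complex span of the functions $\cos nz$ in case (SF), and of $\sin nz$ in case (NS). Put $\mu_*=\mu$ if $\alpha=1$, and $\mu_*=0$ otherwise. Call a real $U\in\mathcal P$ *unstable* if
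$$\int_0^\pi\frac{dz}{(U(z)-c)^2}=0\quad\text{for some $c\in\mathbb C$ with }\operatorname{Im}c>\mu_*.\tag{1.3}$$
For $\mu_*=0$ this is the criterion of [4]. We write $f=\sum_kf_ke^{ikx}$.

**Theorem 2 (prescribed terminal profile).** *Let $U$ be unstable. There are $T_0,\varepsilon_0>0$ and a nonzero $e\in\mathcal P$ with the following property. Let $0<T\le T_0$, and let $(g_k)_{k\ge1}$ be any complex sequence with $\|g\|:=\sum k^s|g_k|\le\varepsilon_0$. Then (1.1) has a regular solution on $[0,T)$, with real-analytic datum and with $V$ continuous up to $t=T$, such that*
$$\int_0^\pi u_k(T,z)\,\overline{e(z)}\,dz=g_k\quad(k\ge1),\qquad \|V(0)-(U,0)\|_{C^r}\le C_{r,T}\|g\|\quad(r\in\mathbb N).$$

**Theorem 3 (density).** *In case (SF), let $U$ be unstable. There is $\delta_0>0$ with the following property. Let $V^0(x,z)$ be real analytic on $\mathbb T^2$ and even in $z$, with $\int_0^\pi\partial_xu^0\,dz=0$ and $\|V^0-(U,0)\|_{H^3}<\delta_0$. For every sufficiently small $T>0$, there are analytic data converging to $V^0$, uniformly on a fixed complex neighbourhood of $\mathbb T^2$, that have regular solutions on $[0,T)$ satisfying (1.2).*

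Section 7 also shows that the main error estimate of [1] fails in the two cases which that paper left for future work.

### 1.3 Method and scope

Near an unstable shear flow, some perturbations of frequency $k$ grow at a rate proportional to $|k|$. We prescribe the fastest-growing components at time $T$ and all other components at time $0$. With the weight $e^{\beta|k|(T-t)}$, both parts gain one horizontal derivative, which is what the nonlinearity loses.

The idea of turning such an instability into a singularity comes from the work of Duchon–Robert [17] and Caflisch–Orellana [18] on vortex sheets. Here the equation is irreversible, the background evolves, and each horizontal mode carries an infinite-dimensional problem with continuous spectrum. We handle these features with an indefinite Lyapunov functional, in the spirit of [19]. It differs from the kinetic energy by a smooth finite-rank form, so the viscous term keeps its good sign up to a bounded error.

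Our data have a finite radius of analyticity. We do not claim that the blow-up is stable or that it occurs for entire data.

## 2. The linearized operator

### 2.1 Unstable profiles

**Lemma 2.1.** *Unstable profiles exist. If $\mu_*=0$, every positive multiple of an unstable profile is unstable.*

*Proof.* Let $U_N\in\mathcal P$ be the partial sums of the cosine or sine series of $\operatorname{sign}(\pi/2-z)$. They are odd about $\pi/2$, so
$$F_N(\sigma)=\int_0^\pi(U_N-i\sigma)^{-2}dz$$
is real for $\sigma>0$. The map $r\mapsto(r-i\sigma)^{-2}$ is Lipschitz on $\mathbb R$, and $U_N$ converges in $L^2$. Hence $F_N(\sigma)\to\pi(1-\sigma^2)/(1+\sigma^2)^2$.

For large $N$ we get $F_N(1/2)>0>F_N(2)$, so $F_N$ has a zero in $(1/2,2)$. Multiplying a profile by $a>0$ multiplies the root $c$ by $a$. Both claims follow. ∎

Fix an unstable $U$. The shear flow
$$\bar V(t,z)=e^{-f_0tJ}e^{\nu t\partial_z^2}(U,0)$$
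solves (1.1) with $w=p=0$. Its components lie in $\mathcal P$ and have degree at most $\deg U$.

### 2.2 The perturbation equation

Write $V=\bar V+W$, and denote first components by a superscript $1$. Define
$$N(W,\widetilde W)=W^1\partial_x\widetilde W-\Big(\int_0^z\partial_xW^1\,dz'\Big)\partial_z\widetilde W .$$
Let $L^2=L^2((0,\pi);\mathbb C)$, and let $L^2_0$ be its mean-zero subspace. Put $X_k=X:=L^2_0\times L^2$ for $k\neq0$, and $X_0=L^2\times L^2$. Unlabelled norms of functions of $z$ are $L^2$ norms. Let $\mathbb P_k$ be the orthogonal projection onto $X_k$, and write $\langle k\rangle=\max(1,|k|)$.

Let $S_k=-\mathbb P_k\partial_z^2$ on $X_k$, with Neumann conditions in case (SF) and Dirichlet conditions in case (NS). This is the operator of the form $\|\partial_z\phi\|^2$ on $X_k\cap H^1$, respectively $X_k\cap H_0^1$. It is self-adjoint and nonnegative, its resolvent is compact, and its graph norm is equivalent to the $H^2$ norm.

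For real $W$ we have $W_{-k}=\overline{W_k}$. The condition $w|_{z=\pi}=0$ means $W_k\in X_k$. Eliminating the pressure gives, for $k\ge0$,
$$
\partial_tW_k+ik\mathcal L(t)W_k+(f_0\mathbb P_kJ+\mu k^\alpha+\nu S_k)W_k=F_k,\qquad F_k=-\mathbb P_kN(W,W)_k,\tag{2.1}
$$
where
$$\mathcal L(t)\phi=\mathbb P_1\Big(\bar V^1\phi-\partial_z\bar V\int_0^z\phi^1\Big).$$
The operator $\mathcal L(t)$ is bounded on $X$, and $\|\mathcal L(t)-\mathcal L(0)\|\le Ct$. Moreover $\mathcal L(0)=\operatorname{diag}(L,U)$, where
$$L\phi=P\Big(U\phi-U'\int_0^z\phi\Big)$$
and $P$ is the orthogonal projection onto $L^2_0$.

### 2.3 An indefinite energy

Call $(\beta,H)$ a *Lyapunov pair* if the following hold.

* $\beta>0$, and $H=I+K$ is self-adjoint and invertible on $X$.
* $K$ has finite rank, with range in $(\mathcal P\cap L_0^2)\times\{0\}$.
* For $A=-i\mathcal L(0)-\beta-\mu_*$ and some $\delta>0$,
$$2\operatorname{Re}\langle HA\phi,\phi\rangle\le-\delta\|\phi\|^2\qquad(\phi\in X).\tag{2.2}$$

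Let $\Pi_\pm$ be the orthogonal projections onto the positive and negative spectral subspaces $X_\pm$ of $H$. Then $X_-\subset\operatorname{Ran}K$. If $\beta>\|\mathcal L(0)\|$, then $(\beta,I)$ is a Lyapunov pair with $X_-=\{0\}$. We call such a pair *trivial*.

**Lemma 2.2.** *There is a Lyapunov pair with $X_-\ne\{0\}$.*

*Proof.* Take $c$ from (1.3) and set $\psi=(U-c)\int_0^z(U-c)^{-2}$. Then $\psi(0)=\psi(\pi)=0$ and $(U-c)\psi'-U'\psi=1$. Thus $0\ne\psi'\in L_0^2$ and $L\psi'=c\psi'$.

The operator $L$ is a compact perturbation of the self-adjoint operator $PU$ on $L^2_0$. By the analytic Fredholm theorem, its nonreal spectrum consists of eigenvalues of finite algebraic multiplicity, which can accumulate only on $\mathbb R$. Choose $\gamma\in(\mu_*,\operatorname{Im}c)$ such that no spectral point has imaginary part $\gamma$. Put $\beta=\gamma-\mu_*$ and $A_1=-iL-\gamma$.

Let $Q_s$ and $Q_u$ be the Riesz projections of $A_1$ for the left and right half-planes. Then $Q_s+Q_u=I$, and $Q_u$ has finite rank. Define, by norm-convergent integrals,
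$$H_0=2\gamma\int_0^\infty\Big[(e^{tA_1}Q_s)^*e^{tA_1}Q_s-(e^{-tA_1}Q_u)^*e^{-tA_1}Q_u\Big]dt .$$
Differentiating the two terms of the integrand gives
$$A_1^*H_0+H_0A_1=-2\gamma(Q_s^*Q_s+Q_u^*Q_u)\le-\gamma I .$$

Modulo compact operators, $e^{tA_1}Q_s$ equals $e^{-\gamma t}e^{-itPU}$, and $e^{-itPU}$ is unitary. The integrand therefore equals $e^{-2\gamma t}I$ modulo compact operators. Hence $H_0-I$ is compact.

The space $\mathcal P\cap L_0^2$ is dense in $L_0^2$. So we can approximate $H_0-I$ in norm by a self-adjoint finite-rank operator $K_1$ with range in that space, closely enough that $H_1=I+K_1$ satisfies
$$A_1^*H_1+H_1A_1\le-\gamma I/2.$$
This inequality makes $H_1$ injective, hence invertible. Testing it on $\psi'$ gives $2(\operatorname{Im}c-\gamma)\langle H_1\psi',\psi'\rangle<0$, so $H_1$ has negative spectrum.

On the second component, $A$ is multiplication by $-iU-\gamma$. Thus $H=\operatorname{diag}(H_1,I)$ has all the required properties. ∎

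## 3. A two-point problem in time

Let $A$ and $H=I+K$ be bounded operators on a Hilbert space $X$ that satisfy (2.2). Assume $H$ is self-adjoint and invertible and $K$ has finite rank. Let $S\ge0$ be self-adjoint with an orthonormal eigenbasis, and assume $\operatorname{Ran}K\subset\operatorname{Dom}S$. Put
$$D(t)=\nu S+\lambda(t)S^{1/2},\qquad 0\le\lambda\in L^1(0,T).$$

**Lemma 3.1.** *There are $\eta_0,C_0>0$, depending only on $A$, $H$ and $\delta$, with the following property. Let $\kappa\ge1$. Let $E(t):X\to X$ and $B:X\to X_-$ be bounded operators, with $E$ measurable, such that for some function $m\ge0$*
$$\|E(t)\|+\|D(t)K\|\le\eta_0\kappa+m(t),\qquad\int_0^Tm\le\eta_0,\qquad\|B-\Pi_-\|\le\eta_0 .$$
*Let $a\in X_+$, $b\in X_-$ and $(\kappa+D)^{-1/2}F\in L^2_tX$. Then the problem*
$$Y'=\kappa AY+EY-DY+F,\qquad\Pi_+Y(0)=a,\qquad BY(T)=b$$
*has a unique solution $Y\in C([0,T];X)$ with $(\kappa+D)^{1/2}Y\in L^2_tX$. It satisfies*
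$$\sup_t\|Y\|+\|(\kappa+D)^{1/2}Y\|_{L^2_tX}\le C_0\Big(\|a\|+\|b\|+\|(\kappa+D)^{-1/2}F\|_{L^2_tX}\Big).\tag{3.1}$$

*Proof.* The forward Cauchy problem is uniquely solvable in the stated class. Indeed, $Y'+(\kappa+D)Y=F$ is solved coordinatewise in the eigenbasis of $S$. The remaining operator $\kappa(A+I)+E$ has norm in $L^1_t$ and is handled by Picard iteration. The energy identities below follow by summing over coordinates.

Set
$$G=\|(\kappa+D)^{1/2}Y\|,\qquad\Phi=\|(\kappa+D)^{-1/2}F\|,\qquad\Sigma=\sup_t\|Y\|.$$
By (2.2),
$$\frac d{dt}\langle HY,Y\rangle\le-\delta\kappa\|Y\|^2-2\|D^{1/2}Y\|^2+C(\|E\|+\|DK\|)\|Y\|^2+2\Phi\,\|(\kappa+D)^{1/2}HY\| .$$
We have $\langle(\kappa+D)KY,KY\rangle\le C(\kappa+m)\|Y\|^2$, so the last norm is at most $C(G+m^{1/2}\|Y\|)$. For small $\eta_0$, Young's inequality gives
$$\frac d{dt}\langle HY,Y\rangle+cG^2\le C\big(\Phi^2+m\|Y\|^2\big).$$

At the endpoints,
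$$\langle HY(0),Y(0)\rangle\le C\|a\|^2-c\|\Pi_-Y(0)\|^2,\qquad\langle HY(T),Y(T)\rangle\ge-C\big(\|b\|^2+\eta_0^2\Sigma^2\big).$$
Integrating in time therefore yields
$$\|Y(0)\|^2+\int_0^TG^2\le C\Big(\|a\|^2+\|b\|^2+\int_0^T\Phi^2+\eta_0\Sigma^2\Big).$$
The ordinary energy inequality $\frac d{dt}\|Y\|^2\le C(G^2+\Phi^2+m\|Y\|^2)$ bounds $\Sigma^2$ by a multiple of the same right side. Absorbing $\eta_0\Sigma^2$ proves (3.1) and uniqueness.

For existence, solve forward from $Y(0)=a+q$ with $q\in X_-$. The map $q\mapsto BY(T)$ is an affine map of the finite-dimensional space $X_-$ into itself. Its linear part is injective by (3.1), so the map is onto. ∎

## 4. The nonlinear problem

Fix any Lyapunov pair, possibly trivial. We choose a small $\eta\in(0,1]$ first, and then a small $T_0\le1$. Let $0<T\le T_0$ and $\tau=T-t$. Constants are independent of $T$ unless indicated otherwise.

### 4.1 Weights and norms

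**Case (SF).** Extend $W$ evenly in $z$ and write $W=\sum_\xi W_\xi e^{i(kx+nz)}$, with $\xi=(k,n)\in\mathbb Z^2$. Set
$$\lambda(t)=\tau^{s-1},\qquad\rho(t)=\frac{T^s+\tau^s}{s},\qquad\omega_\xi(t)=\langle k\rangle^s(1+\eta|k|\tau)^{1-s}+\eta|n| .$$
Let $M_k(t)$ be the Fourier multiplier in $z$ with symbol
$$M_{k,n}(t)=e^{\beta|k|\tau+\rho(t)|n|}\,(1+\eta|n|)\,\omega_\xi(t).$$
Note that $\rho'=-\lambda$ and
$$|k|\le\eta^{-1}\lambda\,\omega_\xi,\qquad|n|\le\eta^{-1}\omega_\xi,\qquad\omega_{\xi_1+\xi_2}\le2(\omega_{\xi_1}+\omega_{\xi_2}).\tag{4.1}$$

**Case (NS).** Set $\lambda=0$ and $M_k(t)=\langle k\rangle^{1/2}e^{\beta|k|\tau}$.

In both cases put
$$Y_k=M_kW_k,\qquad D_k=\nu S_k+\lambda S_k^{1/2},\qquad d_k=\langle k\rangle+D_k .$$
In case (SF), define
$$\|W\|_{\mathcal Y_T}=\sum_{k\in\mathbb Z}\Big(\sup_t\|Y_k\|+\|d_k^{1/2}Y_k\|_{L^2_{t,z}}\Big),\qquad\|F\|_{\mathcal F_T}=\sum_{k\in\mathbb Z}\|d_k^{-1/2}M_kF_k\|_{L^2_{t,z}} .$$
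In case (NS), add $\sum_k\langle k\rangle^{-1/2}\sup_t\|\partial_zY_k\|$ to the first norm, and replace $d_k$ by $\langle k\rangle$ in the second.

The Banach space $\mathcal Y_T$ consists of the real $W$ of finite norm with $Y_k\in C([0,T];X_k)$. In case (NS) we also require $Y_k\in C([0,T];H^1_0)$.

### 4.2 The linear estimate

We impose the conditions
$$Y_0(0)=a_0,\qquad\Pi_+Y_k(0)=a_k,\qquad k^s\,\Pi_-W_k(T)=b_k\qquad(k\ge1),\tag{4.2}$$
where $a_0\in X_0$ is real, $a_k\in X_+$ and $b_k\in X_-$. Write $|(a,b)|=\sum\|a_k\|+\sum\|b_k\|$. In case (NS) we always take $a=0$.

**Lemma 4.1.** *For suitable $\eta$ and $T_0$, the linear equations (2.1), with a given real forcing $F$ satisfying $F_k\in X_k$, have a unique solution $W\in\mathcal Y_T$ obeying (4.2). Moreover,*
$$\|W\|_{\mathcal Y_T}\le C_1\big(|(a,b)|+\|F\|_{\mathcal F_T}\big).$$

*Proof.* For $k\ge1$ the equation becomes
$$Y_k'=kAY_k+E_kY_k-D_kY_k+M_kF_k,$$
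where
$$E_k=-ik\big(M_k\mathcal L(t)M_k^{-1}-\mathcal L(0)\big)-f_0\mathbb P_kJ-(\mu k^\alpha-\mu_*k)+\partial_t\log\omega .$$
The last term is present only in case (SF). It is a multiplier of norm at most $\eta k$.

In case (SF), take $T_0$ so small that $\rho\le\eta$. Then $\log M_{k,n}$ is $3\eta$-Lipschitz in $|n|$. In the cosine basis, the matrix of $\mathcal L(t)$ has bounded entries, and they vanish when $|n-n'|>\deg U$. Hence
$$\|M_k\mathcal L(t)M_k^{-1}-\mathcal L(t)\|\le C\eta,$$
with $C$ independent of $\eta$ and $k$. In case (NS) this difference is zero.

In both cases $|\mu k^\alpha-\mu_*k|\le\eta k+C_\eta$ and $\|D_kK\|\le C(1+\lambda)$. Therefore
$$\|E_k\|+\|D_kK\|\le C(\eta+T)k+m(t),\qquad m=C_\eta(1+\lambda),\qquad\int_0^Tm\le C'_\eta T^s .$$

The terminal condition is $B_kY_k(T)=b_k$, with $B_k=k^s\Pi_-M_k(T)^{-1}$. In case (NS), $B_k=\Pi_-$. In case (SF), $\Pi_-$ involves only finitely many vertical modes, and on these $k^s/M_{k,n}(T)=1+O(\eta)$. So $\|B_k-\Pi_-\|\le C\eta$.

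Choose $\eta$ small and then $T_0$ small. Lemma 3.1 now applies for every $k\ge1$, with $\kappa=k$. For $k=0$ it applies on $X_0$ with $\kappa=1$, $A=-I$, $H=I$ and $E=I-f_0J$. Define the negative modes by conjugation. Summing (3.1) over $k$ completes case (SF).

In case (NS) it remains to bound $\partial_zY_k$. Put $\Delta_k=\|b_k\|+\langle k\rangle^{-1/2}\|M_kF_k\|_{L^2_{t,z}}$, with $b_0=0$. By (3.1),
$$\|Y_k'+\nu S_kY_k\|_{L^2_{t,z}}\le C\langle k\rangle\|Y_k\|_{L^2_{t,z}}+\|M_kF_k\|_{L^2_{t,z}}\le C\langle k\rangle^{1/2}\Delta_k .$$
Since $a=0$, the value $Y_k(0)$ lies in the finite-dimensional space $X_-\subset H_0^1$. Thus $\|Y_k(0)\|_{H^1}\le C\Delta_k$. The standard parabolic estimate, obtained by testing with $S_kY_k$, gives $Y_k\in C_tH^1_0$ and
$$\sup_t\|\partial_zY_k\|+\|S_kY_k\|_{L^2_{t,z}}+\|Y_k'\|_{L^2_{t,z}}\le C\langle k\rangle^{1/2}\Delta_k .\tag{4.3}$$
This completes the proof. ∎

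From now on $\eta$ is fixed.

### 4.3 The bilinear estimate

**Lemma 4.2.** $\ \|N(W,\widetilde W)\|_{\mathcal F_T}\le C_2\|W\|_{\mathcal Y_T}\|\widetilde W\|_{\mathcal Y_T}$. *The same bound holds after applying $\mathbb P_k$ to each mode.*

*Proof in case (NS).* The contribution of horizontal frequencies $k_1,k_2$ to $N_{k_1+k_2}$ has $L^2_z$ norm at most
$$C\|W_{k_1}\|_{H^1}\,|k_2|\,\|\widetilde W_{k_2}\|+C|k_1|\,\|W_{k_1}\|\,\|\widetilde W_{k_2}\|_{H^1}.$$
The forcing norm is $\|F\|_{\mathcal F_T}=\sum_k\|e^{\beta|k|\tau}F_k\|_{L^2_{t,z}}$, and the exponential weight is submultiplicative. The norm of $\mathcal Y_T$ controls
$$\sum_k\Big(\|e^{\beta|k|\tau}W_k\|_{L^\infty_tH^1_z}+\langle k\rangle\|e^{\beta|k|\tau}W_k\|_{L^2_{t,z}}\Big).$$
Put the $H^1$ factor in $L^\infty_t$ and the other factor in $L^2_t$, and sum over $k_1,k_2$.

*Proof in case (SF).* Here $d_k$ is the multiplier with symbol $d_\xi=\langle k\rangle+\lambda|n|+\nu n^2$, and it commutes with $\mathbb P_k$. The constraint gives $W^1_{k,0}=0$ for $k\ne0$. Using evenness in $z$,
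$$N(W,\widetilde W)_\xi=i\sum_{\xi_1+\xi_2=\xi}\sigma(\xi_1,\xi_2)\,W^1_{\xi_1}\widetilde W_{\xi_2},$$
where $\sigma=(k_2n_1-k_1n_2)/n_1$ if $n_1\neq0$, and $\sigma=k_2$ if $\xi_1=0$. No other terms occur.

Abbreviate $\omega=\omega_\xi$ and $\omega_j=\omega_{\xi_j}$, and likewise for $d$. We claim that
$$\omega\,|\sigma|\le C\,\omega_1\omega_2\,d^{1/2}\big(d_1^{1/2}+d_2^{1/2}\big).\tag{4.4}$$
If $\xi_1=0$, this follows from $\omega=\omega_2$, $\omega_1=1$ and $|\sigma|\le d=d_2$.

Suppose $n_1\ne0$, and write $\xi\wedge\xi'=kn'-nk'$. Then
$$|\sigma|\le|\xi_1\wedge\xi_2|=|\xi_1\wedge\xi|=|\xi_2\wedge\xi| .$$
By (4.1), any two frequencies satisfy $|\xi\wedge\xi'|\le C\omega_\xi d_{\xi'}$. Consequently
$$|\sigma|\le C\omega_1\min(d,d_2),\qquad|\sigma|\le C\omega_2\min(d,d_1).$$
Together with $\omega\le2(\omega_1+\omega_2)$, these bounds prove (4.4).

The exponential weight is submultiplicative, and $\ell^2(\mathbb Z)$ with weight $1+\eta|n|$ is a convolution algebra. Hence (4.4) gives, at each time,
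$$\|d_k^{-1/2}M_kN_k\|\le C\sum_{k_1+k_2=k}\Big(\|d_{k_1}^{1/2}Y_{k_1}\|\,\|\widetilde Y_{k_2}\|+\|Y_{k_1}\|\,\|d_{k_2}^{1/2}\widetilde Y_{k_2}\|\Big).$$
Take the $L^2_t$ norm and sum over $k$. ∎

### 4.4 The fixed point

**Proposition 4.3.** *There are $r_0,\varepsilon_0>0$, independent of $T\le T_0$, with the following property. If $|(a,b)|\le\varepsilon_0$, the nonlinear problem (2.1), (4.2) has a unique solution with $\|W\|_{\mathcal Y_T}\le r_0$. It vanishes for $(a,b)=0$ and depends on $(a,b)$ with Lipschitz constant at most $2C_1$.*

*Proof.* Take $r_0=(4C_1C_2)^{-1}$ and $\varepsilon_0=r_0/(2C_1)$. Map $W$ to the solution from Lemma 4.1 with forcing $-\mathbb P_kN(W,W)_k$. By Lemma 4.2, this map preserves the ball of radius $r_0$ and has Lipschitz constant at most $2C_1C_2r_0=1/2$ there. The contraction principle gives all the assertions. ∎

We record two consequences of the definition of the norm:
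$$\sum_k\langle k\rangle^s\sup_t\|W_k\|\le\|W\|_{\mathcal Y_T},\qquad\int_t^T\sum_k|k|\,\|W_k(t')\|\,dt'\le C\tau^s\|W\|_{\mathcal Y_T}.\tag{4.5}$$
The first is immediate. In case (NS), the second follows from Cauchy–Schwarz in time. In case (SF), it follows from the stronger bound
$$\sum_k|k|\,\|W_k(t)\|_{L^\infty_z}\le C\tau^{s-1}\|W\|_{\mathcal Y_T},\tag{4.6}$$
which is a consequence of (4.1). In both cases $\sum_k\|W_k\|_{C([0,T];H^1)}<\infty$, so $V$ is continuous up to $t=T$.

## 5. Regularity and proof of Theorem 2

Let $W$ be given by Proposition 4.3. Put $V=\bar V+W$ and $w=-\int_0^z\partial_xu$. Define $p(t,x)$, with zero mean, by
$$\partial_xp=\frac1\pi P_{\neq0}\Big(\nu\,[\partial_zu]_{z=0}^{z=\pi}+\int_0^\pi\big(f_0v-\partial_x(u^2)\big)dz\Big),\tag{5.1}$$
where $P_{\ne0}$ removes the mean in $x$. This restores the part of the equation removed by $\mathbb P_k$, so $(V,w,p)$ solves (1.1).

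**Lemma 5.1.** *This solution is regular on $[0,T)$. Its datum is real analytic, and $\|W(0)\|_{C^r}\le C_{r,T}\|W\|_{\mathcal Y_T}$.*

*Proof.* In case (SF),
$$\sum_\xi e^{\beta|k|\tau+T^s|n|/s}\,|W_\xi(t)|\le C\|W\|_{\mathcal Y_T}.\tag{5.2}$$
This gives spatial analyticity for $t<T$ and the bound on the datum. Smoothness in time follows from the equation by induction.

In case (NS), each $W_k(0)$ lies in $X_-$, a fixed finite-dimensional space of trigonometric polynomials. Also $\|W_k(0)\|\le e^{-\beta|k|T}\|W\|_{\mathcal Y_T}$. (For $k<0$, take conjugates.) This proves the assertions about the datum. Analyticity in $x$ for $t<T$ follows from the weight.

It remains to prove smoothness in $(t,z)$. We work on compact time subintervals of $(0,T)$. Membership in a space of functions of $(t,z)$ will mean smoothness in $x$ with values in that space. Write
$$(\partial_t-\nu\partial_z^2)V=R.$$
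By (1.1) and (5.1), $R$ involves at most one $z$-derivative of $V$, possibly evaluated at a wall.

By (4.3), $V\in H^1_tL^2_z\cap L^2_tH^2_z\cap C_tH^1_z$. Hence $V,w\in L^\infty$ and $\partial_zV\in L^4_tL^\infty_z$, so $R\in L^4_{t,z}$. We now use the standard estimates for the one-dimensional Dirichlet heat equation [20, Chapters II and IV], with cutoffs in time.

The $L^4$ estimate gives $\partial_tV,\partial_z^2V\in L^4$. By parabolic embedding, $V\in C^{\ell/2,\ell}_{t,z}$ for $\ell=9/8$. If $V\in C^{\ell/2,\ell}$ for a noninteger $\ell>1$, then $R\in C^{(\ell-1)/2,\ell-1}$, and the Schauder estimate gives $V\in C^{(\ell+1)/2,\ell+1}$. By induction, $V$ is smooth. ∎

**Proof of Theorem 2.** Use the pair from Lemma 2.2 and fix a unit vector $(e,0)\in X_-$. Apply Proposition 4.3 with $a=0$ and $b_k=k^sg_k(e,0)$. Then $\|W\|_{\mathcal Y_T}\le2C_1\|g\|$, and
$$\langle u_k(T),e\rangle=\langle\Pi_-W_k(T),(e,0)\rangle=g_k\qquad(k\ge1).$$
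Lemma 5.1 gives the remaining assertions. ∎

## 6. Blow-up

Keep this Lyapunov pair and this function $e\in\mathcal P\cap L^2_0$. For any solution from Proposition 4.3, put $h_k(t)=\langle u_k(t),e\rangle$.

**Lemma 6.1.** *For $k\ge1$,*
$$|h_k(t)-h_k(T)|\le C\|W\|_{\mathcal Y_T}\,k^{-s}(k\tau+\tau^s).$$

*Proof.* Write the equation for $u$ in conservation form and test it with $e$. The pressure drops out because $e$ has mean zero, and all boundary terms vanish. We obtain
$$h_k'=-ik\langle(u^2)_k,e\rangle+\langle(wu)_k,e'\rangle+f_0\langle v_k,e\rangle+\nu\langle u_k,e''\rangle-\mu k^\alpha h_k .$$
In each product $u_lu_{k-l}$, one index has modulus at least $k/2$. So (4.5) gives $\|(u^2)_k\|_{L^1_z}\le Ck^{-s}\|W\|_{\mathcal Y_T}$. Every term except the second is therefore bounded by $Ck^{1-s}\|W\|_{\mathcal Y_T}$.

For the second term, split the sum according to $|l|\le2k$ or $|l|>2k$:
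$$\|(wu)_k\|_{L^1_z}\le C\sum_l|l|\,\|u_l\|\,\|u_{k-l}\|\le Ck^{1-s}\|W\|_{\mathcal Y_T}+Ck^{-s}\sum_l|l|\,\|W_l\| .$$
Integrate over $(t,T)$ and use (4.5). ∎

Define a lacunary sequence by
$$g^\sharp_{2^j}=2^{-sj}j^{-2}\quad(j\ge1),\qquad g^\sharp_k=0\ \text{ otherwise}.$$
Then $\|g^\sharp\|<2$.

**Lemma 6.2.** *Suppose $h_k(T)=\epsilon g_k^\sharp+O(e^{-ck})$ for $k\ge1$, with $\epsilon,c>0$. Then (1.2) holds.*

*Proof.* The first inequality in (1.2) follows from $w=-\int_0^z\partial_xu$. For the second, put
$$Q(t,x)=\int_0^\pi w\,\overline{e'}\,dz.$$
Integration by parts gives $Q_l=il\,h_l$. In particular, $|Q_l|\le C|l|$.

Take $\chi\in C_c^\infty(I)$ with zeroth Fourier coefficient $\chi_0=1$. For $k=2^j$, consider
$$(\chi Q)_k=\sum_l\chi_{k-l}Q_l.$$
The terms with $|l-k|\ge k/2$ have $|l|\le3|l-k|$, so their sum is $O(1)$. Among the remaining indices, only $l=k$ is a power of $2$. Lemma 6.1 therefore gives
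$$|(\chi Q)_k|\ge k^{1-s}\big(\epsilon j^{-2}-C(k\tau+\tau^s)\big)-C .$$

Let $\ell=|\log\tau|$, and choose $j$ so that $k\le\tau^{-1}\ell^{-3}<2k$. For small $\tau$ we have $j\le2\ell$ and $k\tau+\tau^s\le2\ell^{-3}$. Hence $|(\chi Q)_k|\ge c'\tau^{s-1}\ell^{-5}$ for some $c'>0$. Since $|(\chi Q)_k|\le C\|w(t)\|_{L^1(I\times(0,\pi))}$, the lemma follows. ∎

**Proof of Theorem 1.** Take $U$ from Lemma 2.1, and use the solution constructed for Theorem 2 with $g=\epsilon g^\sharp$ and $0<\epsilon\le\varepsilon_0/2$.

Part (a) is Lemma 6.2. Part (b) follows from the continuity noted in §4.4, together with (4.6) and (5.2).

If $f_0=0$, the second components of $\bar V$ and of the data $(a,b)$ vanish. The fixed-point iteration preserves this property, which proves (c).

If $\mu_*=0$, first scale $U$ so that $\|U\|_{C^r}<\varepsilon/2$. Then fix $T\le T_0$, and finally take $\epsilon$ small. This proves (d). ∎

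**Proof of Theorem 3.** We begin with an observation valid for any Lyapunov pair. Suppose $W$ has continuous Fourier coefficients satisfying $|W_\xi(t)|\le Ce^{-c|\xi|}$ on a fixed interval $[0,t_1]$. As $T\to0$, the weights converge, uniformly for $t\in[0,T]$, to
$$(1+\eta|n|)(\langle k\rangle^s+\eta|n|)\le C(1+|\xi|)^2.$$
The $L^2_t$ terms of the norm tend to zero, because $\int_0^T\lambda\to0$. Dominated convergence and Cauchy–Schwarz in $k$ give
$$\limsup_{T\to0}\|W\|_{\mathcal Y_T}\le C\|W(0)\|_{H^3},\tag{6.1}$$
with $C$ independent of $W$.

Let $W^0=V^0-(U,0)$. First use a trivial pair, for which (4.2) is an initial condition. Apply (6.1) to the time-independent function $W^0$. If $\delta_0$ is small, the data $a_k=M_k(0)W^0_k$ satisfy the hypothesis of Proposition 4.3 for some terminal time $T_1>0$. We obtain a solution $W^*$ with $W^*(0)=W^0$. By (5.2), its coefficients decay exponentially, uniformly on $[0,T_1/2]$.

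Now use the pair from Lemma 2.2, with terminal time $T<T_1/2$. Let $(a^*,b^*)$ be the data of $W^*|_{[0,T]}$ in (4.2). They satisfy $|(a^*,b^*)|\le2\|W^*\|_{\mathcal Y_T}$. By (6.1), if $\delta_0$ is small, then for all sufficiently small $T$,
$$\|W^*\|_{\mathcal Y_T}\le r_0,\qquad|(a^*,b^*)|\le\varepsilon_0/2.$$
So $W^*$ is the solution that Proposition 4.3 assigns to $(a^*,b^*)$.

For $0<\epsilon\le\varepsilon_0/4$, let $W^\epsilon$ be the solution with data $a^*$ and $b_k^*+\epsilon k^sg^\sharp_k(e,0)$. Since $b_k^*$ decays exponentially, Lemma 6.2 shows that this solution satisfies (1.2). Moreover $\|W^\epsilon-W^*\|_{\mathcal Y_T}\le4C_1\epsilon$. Applying (5.2) to the difference shows that $W^\epsilon(0)\to W^0$ uniformly on a fixed complex neighbourhood of $\mathbb T^2$. ∎

## 7. A consequence for physics-informed neural networks

When horizontal viscosity is present, [1, Theorem 4.2] bounds the error $\mathcal E$ of a tanh network, measured in $L^2_tH^m$, by
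$$\mathcal E^2\le C\big(\mathcal E_G^2(1+\lambda_p^{-1/2})+\mathcal E_G\big)\exp\big(C(1+\mathcal E_G^2/\lambda_p)\big).\tag{7.1}$$
Here $\mathcal E_G^2$ is the sum of the squared equation, initial and boundary residuals of order $m$, plus a penalty equal to $\lambda_p$ times the squared $L^2_tH^{m+3}$ norm of the network. The constant $C$ is independent of the network and of $\lambda_p>0$. The vertically viscous and inviscid cases were left for future work.

**Corollary 4.** *In case (SF) with $\mu=0$ and any $\nu\ge0$, there are a global analytic solution and a time interval for which (7.1) fails, for every $m$ and every $C$.*

*Proof.* The solution is $\bar V$, with zero temperature, and the interval is $[0,T_*]$ with $T_*=T_0/2$. Put $r=m+3$, and fix a small $\theta>0$. For large $j$, let $V^j=\bar V+W^j$ be the solution constructed for Theorem 2 with terminal time $T_*+\theta/j$ and a single nonzero coefficient $g_j=j^{-r-1-s}$. The norm of $W^j$ is at most $Cj^{-r-1}$. These solutions have three properties.

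1. On $[0,T_*]$ we have $\tau\ge\theta/j$. So (5.2) bounds $V^j$ in $C^{r+1}_{x,z}$, uniformly in $j$. Hence $w^j$ and $p^j$ are uniformly bounded in $C^r_{x,z}$.

2. The iteration preserves $2\pi/j$-periodicity in $x$, and the zero mode of $W^j(0)$ vanishes. So (5.2) gives $\|W^j(0)\|_{C^r}\le Ce^{-cj}$.

3. If $\theta$ is small and $j$ is large, Lemma 6.1 gives $|h_j(t)|\ge g_j/2$ on $[T_*-\theta/j,T_*]$. Hence $\|W^j\|_{L^2(0,T_*;L^2)}\ge c'j^{-r-3}$.

Each $(V^j,w^j,p^j)$ is a smooth exact solution on $[0,T_*]$. Tanh networks approximate it arbitrarily well in any Sobolev norm [1, Lemma A.1]. Regard sufficiently accurate such networks as approximations to $\bar V$, and take $\lambda_p=e^{-2cj}$.

By properties 1 and 2, $\mathcal E_G=O(e^{-cj})$. The right side of (7.1) is then $O(e^{-cj})$. By property 3, the left side is at least a positive multiple of $j^{-2r-6}$. This is a contradiction for large $j$. ∎

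## References

1. R. Hu, Q. Lin, A. Raydan, S. Tang, *Higher-order error estimates for physics-informed neural networks approximating the primitive equations*, arXiv:2209.11929.
2. C. Cao, E. S. Titi, *Global well-posedness of the three-dimensional viscous primitive equations of large scale ocean and atmosphere dynamics*, Ann. of Math. 166 (2007).
3. C. Cao, J. Li, E. S. Titi, *Global well-posedness of the three-dimensional primitive equations with only horizontal viscosity and diffusion*, Comm. Pure Appl. Math. 69 (2016).
4. M. Renardy, *Ill-posedness of the hydrostatic Euler and Navier–Stokes equations*, Arch. Ration. Mech. Anal. 194 (2009).
5. Q. Lin, X. Liu, E. S. Titi, *On the effect of fast rotation and vertical viscosity on the lifespan of the 3D primitive equations*, arXiv:2203.04922.
6. D. Gérard-Varet, N. Masmoudi, V. Vicol, *Well-posedness of the hydrostatic Navier–Stokes equations*, Anal. PDE 13 (2020).
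7. M. Paicu, P. Zhang, Z. Zhang, *On the hydrostatic approximation of the Navier–Stokes equations in a thin strip*, arXiv:1904.04438.
8. Q. Lin, C. Tan, *Global well-posedness for the 2D primitive equations with subcritical horizontal dissipation*, arXiv:2610.04840.
9. E. Abdo, Q. Lin, C. Tan, *Well-posedness and ill-posedness of the primitive equations with fractional horizontal dissipation*, arXiv:2508.12883.
10. C. Tan, Z. Ye, *Global well-posedness of the 2D primitive equations with fractional horizontal dissipation*, arXiv:2511.02723.
11. C. Cao, S. Ibrahim, K. Nakanishi, E. S. Titi, *Finite-time blowup for the inviscid primitive equations of oceanic and atmospheric dynamics*, Comm. Math. Phys. 337 (2015).
12. T. K. Wong, *Blowup of solutions of the hydrostatic Euler equations*, Proc. Amer. Math. Soc. 143 (2015).
13. S. Ibrahim, Q. Lin, E. S. Titi, *Finite-time blowup and ill-posedness in Sobolev spaces of the inviscid primitive equations with rotation*, J. Differential Equations 286 (2021).
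14. C. Collot, S. Ibrahim, Q. Lin, *Stable singularity formation for the inviscid primitive equations*, Ann. Inst. H. Poincaré Anal. Non Linéaire 41 (2024).
15. C. Collot, S. Ibrahim, L. Qian, *Near-blowup asymptotic analysis and analytical extension for the inviscid primitive equations*, arXiv:2610.28403.
16. X. Chen, H. Okamoto, *Global existence of solutions to the Proudman–Johnson equation*, Proc. Japan Acad. Ser. A 76 (2000).
17. J. Duchon, R. Robert, *Global vortex sheet solutions of Euler equations in the plane*, J. Differential Equations 73 (1988).
18. R. E. Caflisch, O. F. Orellana, *Singular solutions and ill-posedness for the evolution of vortex sheets*, SIAM J. Math. Anal. 20 (1989).
19. Ju. L. Daleckii, M. G. Krein, *Stability of Solutions of Differential Equations in Banach Space*, Amer. Math. Soc., 1974.
20. O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva, *Linear and Quasilinear Equations of Parabolic Type*, Amer. Math. Soc., 1968.
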